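# Isolated analytic steady flows of an ideal fluid and particle trajectories in imaginary time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Steady flows of a two-dimensional ideal fluid usually come in infinite-dimensional families, and it has been an open problem whether a smooth one can be isolated. We construct real-analytic steady flows, in annular domains with analytic walls, whose only steady neighbours in the Lipschitz norm of the vorticity are their own multiples. Such behaviour is in fact generic in a family of thin, mirror-symmetric flows with a line of stagnation: the shape of the vessel determines the whole vorticity profile. The proof rests on the analyticity of particle trajectories in flows of limited smoothness. In imaginary time the steady Euler equation becomes a wave equation, and a single analytic vessel can be made to perform infinitely many wave experiments. Bounds on time-Taylor coefficients, combined with a Doppler effect, carry any competing flow through all these experiments, which then identify it.

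## 1. Introduction

Stokes (1842) noticed that a plane flow of ideal fluid is steady as soon as its vorticity is a function of its stream function. Since this function is arbitrary, one expects that a steady flow can be deformed in infinitely many ways without moving the walls. The geometric picture of Arnold (1966) suggests the same: near a steady flow there should be another one on each isovortical sheet.

By a *steady flow* in a bounded plane domain $\Omega$ we mean a field $\mathbf u=\nabla^\perp\psi$, with $\psi$ constant on each wall, whose vorticity $\omega=\nabla^2\psi$ is Lipschitz and satisfies $\mathbf u\cdot\nabla\omega=0$. Multiples of a steady flow are steady. We call $\mathbf u$ *isolated* if there is $\delta>0$ such that every steady flow in $\Omega$ with $\|\tilde\omega-\omega\|_{W^{1,\infty}}<\delta$ is a multiple of $\mathbf u$. Nothing is assumed about the circulation, symmetry or further smoothness of the competitor. An isolated flow is therefore also isolated in the $C^1$, $C^k$, $C^\infty$ and analytic topologies.

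Drivas & Elgindi (2023, Problem 1) raised the question of isolated steady flows in connection with long-time relaxation, and conjectured that none exists in the $C^1$ topology of the vorticity. We settle the smooth case of this question: *isolated real-analytic steady flows exist, and they are generic in an infinite-dimensional family.* The precise statement is in Section 2.1.

Most earlier results point the other way. Choffrut & Šverák (2012) confirmed Arnold's picture for non-degenerate flows without stagnation points in annular domains. Further families were built by Constantin, Drivas & Ginsberg (2021), Danielski & Shnirelman (2024) and Elgindi & Huang (2026). The rigidity theorems of Hamel & Nadirashvili (2023) and Drivas & Nualart (2024) force a flow to be circular or parallel, but leave its profile free. From the latter paper we borrow the observation that a non-vanishing vorticity gradient prevents a line of stagnation from breaking into eddies, which makes the problem overdetermined.

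Two kinds of isolated flows have been published. Enciso, Kepplinger & Peralta-Salas (2024) found smooth ones on certain curved three-manifolds, using chaotic streamlines, which are unavailable in the plane. The work closest to ours is that of Enciso, Fernández & Nualart (2026). They construct plane flows with discontinuous vorticity that are isolated in $L^\infty$, and flows with vorticity in $W^{k,\infty}\setminus C^k$ that are isolated in $W^{k,\infty}$. There the streamlines are pinned by singularities that cannot move in the chosen norm. An analytic flow has no such singularities, and those authors record the smooth problem as open.

Our starting point is the idea of Zheligovsky & Frisch (2014). Fluid trajectories are analytic in time even when the flow is barely smooth, and this can be proved by bounding operators of order zero in a Banach algebra and by applying generating functions to recurrence relations. Analyticity of trajectories goes back to Serfati (1995); see also Shnirelman (2012) and, for streamlines, Constantin & Escher (2011) and Nadirashvili (2013). We use it to follow the particles of an unknown competitor for an *infinite imaginary time*.

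Several other ingredients have precursors. Turning an elliptic equation into a hyperbolic one by complexification is due to Lewy (1929). Propagation of analyticity for regular hyperbolic systems is due to Alinhac & Métivier (1984). Cheng & Yamamoto (2002) and Kian *et al.* (2019) used analyticity to pack many measurements into one, and Castro (2013) showed how a string can be observed from a moving point. Our last step combines linearisation, as in Isakov (1993), with the proof of the Borg–Marchenko theorem given by Bennewitz (2001).

The paper is organised as follows. In Section 2 we construct the flows, state the theorem and reduce it to a matching problem. Section 3 develops the theory in imaginary time. In Section 4 we choose the vessel and solve the matching problem. Section 5 contains concluding remarks. Two arguments about ordinary differential equations are given in the appendices.

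## 2. Steady flows with a line of stagnation

### 2.1. A family of analytic flows

Take any real-analytic Jordan curve with an axis of symmetry. After a similarity it has a unit-speed, $2\pi$-periodic parametrisation $z_0:\mathbb R\to\mathbb C$ with $z_0(-s)=\overline{z_0(s)}$, $z_0(0)=0$ and $z_0'(0)=i$. We dilate it by $1/\varepsilon$, where $\varepsilon>0$ is small in terms of $z_0$ only. Constants $C$ depend at most on $z_0$.

Functions of $s$ will have period $2\pi/\varepsilon$ and Fourier coefficients $f_k$, $k\in\varepsilon\mathbb Z$. We use the algebra norms
$$\|f\|_\sigma=\sum_k e^{\sigma|k|}|f_k| .$$
If $f$ also depends continuously on a label $a\in[0,1]$, then $|f_k|$ means $\max_a|f_k(a)|$.

Let $\mathcal Z$ be the set of periodic curves $z$ with
$$z(-s)=\overline{z(s)},\qquad z(0)=0,\qquad \|z'(s)-z_0'(\varepsilon s)\|_{25}<\varepsilon .$$
It is an open ball in a real Banach space. Let $\mathcal F$ be the set of functions $F$ that are holomorphic in $|a|<4$, real for real $a$, and satisfy $|F-1|\le\varepsilon$.

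For $z\in\mathcal Z$, the map $(x,s)\mapsto z(s-ix)$, $|x|<2$, gives conformal coordinates near the curve. Its conformal factor is $J=-z'(s-ix)\,z'(-s-ix)$. Consider functions holomorphic in the complex disk $|x|<2$, with the algebra norm
$$\|f\|_{\mathcal A}=\sum_k\sup_{|x|<2}e^{(25-|x|)|k|}|f_k(x)| .$$
Since $|z_0'|=1$, we have $\|J-1\|_{\mathcal A}\le C\varepsilon$. The average
$$\langle f\rangle(x,s)=\int_0^1\!\!\int_{|\zeta|\le1-\xi}f(x\xi,\,s+ix\zeta)\,d\zeta\,d\xi$$
has norm one in $\mathcal A$. One checks mode by mode that $(\partial_x^2+\partial_s^2)\big(\tfrac12x^2\langle f\rangle\big)=f$.

For $F\in\mathcal F$ the contraction principle gives a solution of
$$a=x\,\langle JF(a)\rangle^{1/2},\qquad \|a-x\|_{\mathcal A}\le C\varepsilon, \tag{2.1}$$
which is real for real arguments and even in $s$. Then
$$\psi=\tfrac12a^2,\qquad \omega=F(a),\qquad \Omega=\{|a|<1\} \tag{2.2}$$
is a steady flow. It is analytic in the closure of an annular domain with analytic walls, and it stagnates on the curve $z$.

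**Theorem.** *For small $\varepsilon$ there is a dense $G_\delta$ subset of $\mathcal Z$ such that, for every $z$ in it and every $F\in\mathcal F$ with $F'\neq0$ on $[-1,1]$, the flow (2.2) is isolated.*

One may take $F=1+\varepsilon a/4$. Undoing the dilation, we see that every neighbourhood of a mirror-symmetric analytic Jordan curve contains an analytic vessel with an isolated analytic steady flow.

We shall need one more property of the norms. If $f\in\mathcal A$ and $\sigma\le23$, Taylor's formula and Cauchy's inequalities show that the substitution $\eta\mapsto f(\pm(a+\eta),s)$ is bounded and Lipschitz on $\|\eta\|_\sigma\le1/4$, with constants $C\|f\|_{\mathcal A}$. In particular, another contraction gives the walls of $\Omega$ as $x=\pm\beta_\pm(s)$, with $\|\beta_\pm-1\|_{21}\le C\varepsilon$.

### 2.2. Analyticity of trajectories: a proof in Fourier space

Let $\mathcal P$ be the set of Lipschitz functions on $[0,1]$ with $|F-1|\le2\varepsilon$ and $|F'|\le2\varepsilon$. We call them *profiles*.

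Consider a flow between one wall of $\Omega$ and an unknown line of stagnation, with stream function $a^2/2$ and vorticity $F(a)$, where $0\le a\le1$ and $F\in\mathcal P$. Write its streamlines as $x=\pm h(a,s)$. Since $\psi_x=\pm a/h_a$ and $\psi_s=-ah_s/h_a$, the equation $\psi_{xx}+\psi_{ss}=JF$ becomes
$$\partial_a\Big(a^2\,\frac{1+h_s^2}{2h_a^2}\Big)-\partial_s\Big(a^2\frac{h_s}{h_a}\Big)=aF(a)J(\pm h,s),\qquad h(1,s)=\beta_\pm(s). \tag{2.3}$$
In terms of the displacement $\eta=h-a$ this reads
$$\partial_a\big(a^2(\eta_a-f_1)\big)+\partial_s\big(a^2(\eta_s-f_2)\big)=0, \tag{2.4}$$
where
$$f_1=\frac{1+\eta_s^2}{2(1+\eta_a)^2}-\frac12+\eta_a-\frac1{a^2}\int_0^a a'(FJ-1)\,da',\qquad f_2=\frac{\eta_a\eta_s}{1+\eta_a}.$$
We understand (2.4) weakly, with $C^1$ test functions that vanish at $a=1$.

**Lemma 1.** *For each $F\in\mathcal P$ and each sign, (2.3) has a real solution, even in $s$, with $\|\eta\|_{20}+\|\eta_a\|_{20}+\|\eta_s\|_{20}\le C\varepsilon$. It depends continuously on $J$, on $\beta_\pm$, and on $F$ in the uniform norm. It is the only real $C^1$ solution with $|\nabla\eta|$ below a small absolute constant.*

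*Proof.* Regard $f_1,f_2$ as given. Appendix A shows that the linear problem (2.4) has a solution with
$$\|\eta_a\|_{20}+\|\eta_s\|_{20}\le C\big(\|f_1\|_{20}+\|f_2\|_{20}+\|\beta_\pm-1\|_{21}\big).$$
By the algebra property, on a ball of small radius $r$ the functions $f_j$ have size $C(\varepsilon+r^2)$ and Lipschitz constant $C(\varepsilon+r)$. The contraction principle gives existence, the symmetries and continuous dependence.

Let $v$ be the difference of two solutions with $|\nabla\eta|\le c_0$. The corresponding $f_j$ differ by at most
$$Cc_0|\nabla v|+C\varepsilon a^{-2}\int_0^a a'|v|\,da' .$$
The inequalities of Hardy and Poincaré give
$$\Big\|a^{-1}\int_0^a a'|v|\,da'\Big\|_{L^2}\le2\|av\|_{L^2}\le2\|av_a\|_{L^2}.$$
Testing with $v$ yields $\|a\nabla v\|_{L^2}\le C(c_0+\varepsilon)\|a\nabla v\|_{L^2}$, so $v=0$. ∎

Thus all streamlines, including the line of stagnation, extend to $|\mathrm{Im}\,s|<20$, although $F$ is only Lipschitz. Integrating (2.3) in $a$ shows that $h$ is $C^2$ for $a>0$, also for complex $s$.

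### 2.3. Reduction to a matching problem

Fix $z\in\mathcal Z$ and $F\in\mathcal F$, and hence $\Omega$. Call a pair $(\tilde F^+,\tilde F^-)\in\mathcal P^2$ *admissible* if the two solutions given by Lemma 1 have the same line of stagnation:
$$\tilde h^+(0,s)=-\tilde h^-(0,s).$$
The pair $F^\pm(a)=F(\pm a)$ is admissible. Call $z$ *rigid* if, for every $F\in\mathcal F$, there is no other admissible pair. Sections 3 and 4 prove the following statement.

**Proposition.** *Rigid curves are dense in $\mathcal Z$.*

We first deduce the theorem from it.

*i. Genericity.* The sets $\mathcal F$ and $\mathcal P$ are compact for locally uniform and uniform convergence, respectively, and the fixed points above depend continuously on their data. Hence those $z$ for which some $F$ has an admissible pair at uniform distance at least $1/n$ from $(F^+,F^-)$ form a closed set. The rigid curves thus form a dense $G_\delta$. We remove from it the curves that trace circles, a closed nowhere dense set.

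Let $z$ be one of the remaining curves, and let $F'\ne0$ on $[-1,1]$. Let $\tilde\psi$ be the stream function of a steady flow with $\|\tilde\omega-\omega\|_{W^{1,\infty}}<\delta$. We let $\delta\to0$, everything else being fixed.

*ii. The circulation.* Up to a constant, $\tilde\psi=\psi+\phi+\gamma\Theta$. Here $\Theta$ is harmonic with wall values $0$ and $1$, and $\|\phi\|_{C^2}=O(\delta)$ by the Schauder estimate.

We claim that $\nabla^\perp\Theta\cdot\nabla\omega\not\equiv0$. Otherwise $\Theta=\Theta(a)$, and $\Theta'(0)\ne0$ by uniqueness for the Cauchy problem. The relations
$$\Theta''|\nabla a|^2+\Theta'\nabla^2a=0,\qquad |\nabla a|^2+a\nabla^2a=F(a)$$
then make $|\nabla a|$ and $\nabla^2a$ functions of $a$ near $a=0$. The curve $a=0$ would have constant curvature, which we excluded.

Steadiness gives $\gamma\,\nabla^\perp\Theta\cdot\nabla\tilde\omega=O(\delta)$. Hence $\gamma=O(\delta)$, and $\tilde\psi\to\psi$ in $C^2$.

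*iii. The line of stagnation persists.* Near the walls $\nabla\tilde\psi\neq0$, so $\tilde\omega$ is constant on each wall. Since $\tilde\omega_x$ has one sign and stays away from zero, $(\tilde\omega,s)$ are bi-Lipschitz coordinates, and $\tilde\psi$ is a function of $\tilde\omega$.

Also $\tilde\psi_{xx}>0$, and $\tilde\psi_x$ changes sign. Thus $\tilde\psi$ attains its minimum, which we normalise to zero, exactly on a graph $x=x_0(s)$. Put $\tilde a=\mathrm{sign}(x-x_0)(2\tilde\psi)^{1/2}$. Taylor's formula in $x$, applied to $\tilde\psi$ and $\nabla\tilde\psi$ at $x_0$, shows that $\nabla\tilde a=\nabla\tilde\psi/\tilde a$ is continuous across the graph and that $\tilde a\to a$ in $C^1$.

It follows that $\tilde\omega=f(\tilde a)$, with $|f-1|\le\varepsilon+o(1)$ and $|f'|\le\varepsilon+o(1)$. Let $\pm d_\pm$ be the wall values of $\tilde a$, so that $d_\pm\to1$. On the two sides of the graph, the functions $\tilde\psi/d_\pm^2$ give solutions of (2.3) with profiles $f(\pm d_\pm a)/d_\pm^2\in\mathcal P$. By Lemma 1 these profiles form an admissible pair.

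Rigidity and Lemma 1 now give $\tilde\psi=d_\pm^2\psi$ on the two sides. Continuity of $\tilde\omega$ gives $d_+=d_-$. This proves the theorem, granted the Proposition.

## 3. The flow in imaginary time

### 3.1. Basic equations

By mirror symmetry, a moving particle that starts at $s=0$ has imaginary $s$ at imaginary times. We put $s=-it$. Since $h$ is real and even, $h(a,-it)$ is real for $|t|<20$.

The Cartesian combinations $X+iY$ and $-(X-iY)$ continue to the real coordinates
$$p=z(-i(t+x)),\qquad q=-z(i(t-x)). \tag{3.1}$$
They are $C^1$-close to $t+x$ and $t-x$, within $O(\varepsilon)$, and $dp\,dq=J(dt^2-dx^2)$. Define $\psi$ to be $a^2/2$ on the continued streamline with label $a$. Reversing the calculation that led to (2.3), we obtain the wave equation
$$-4\psi_{pq}=F(a),$$
with zero Cauchy data on the curve $a=0$. This motivates a definition.

A *layer* with profile $F\in\mathcal P$ on an interval $I$ is a Lipschitz function $Q(a,p)$ on $[0,1]\times I$, with $\frac12\le Q_p\le2$ and $1\le-Q_a\le4$, such that the function defined by $\psi(p,Q(a,p))=a^2/2$ satisfies
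$$4\psi_p=\int_q^{S(p)}F(a(p,q'))\,dq' . \tag{3.2}$$
Here $S=Q(0,\cdot)$ is the *curve* of the layer, and $b=Q(1,\cdot)$ is its *wall*. We write $P(a,\cdot)$ for the inverse of $Q(a,\cdot)$, and $R=S^{-1}$. A layer is *analytic* if $Q$ and $Q_a$ extend continuously to complex $p$ near $I$, holomorphically in $p$.

A *double layer* is a pair of layers $Q^+(a,p)$ and $Q^-(a,q)$ whose curves are $S$ and $S^{-1}$. Its walls are denoted by $b_\pm$.

By Lemma 1, every admissible pair yields an analytic double layer for $p,q\in[-10,10]$, with $S(p)=p+O(\varepsilon)$ in $C^1$. Its walls are the continued walls of $\Omega$. They are therefore *the same for all admissible pairs*.

From now on $|S'-1|\le\mu_0$ and $\varepsilon\le\mu_0$, where $\mu_0$ is a small absolute constant. The formulae below hold for $p\ge\inf I+5$. Introduce the characteristic triangle
$$\mathcal T(p,q)=\{(p',q'):\ p'\le p,\ q\le q'\le S(p')\}$$
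and the measure $dF=F(0)\delta_0+F'\,da$. Integration of (3.2), and then integration by parts, give
$$2a^2=4\psi=\iint_{\mathcal T}F, \tag{3.3}$$
$$\begin{aligned}
A&\equiv2\psi_p=\tfrac12\int_q^{S(p)}F\,dq'=\tfrac12\int_{[0,a]}\big(Q(a',p)-q\big)\,dF(a'),\\
B&\equiv-2\psi_q=\tfrac12\int_{R(q)}^pF\,dp'=\tfrac12\int_{[0,a]}\big(p-P(a',q)\big)\,dF(a').
\end{aligned}\tag{3.4}$$
Thus $Q_p=A/B$ and $Q_a=-2a/B$ are continuous for $a>0$, and
$$|\mathcal T|=2a^2(1+O(\varepsilon)),\qquad Q_p=\frac{S(p)-q}{p-R(q)}\,(1+O(\varepsilon)). \tag{3.5}$$
In particular $Q_p=1+O(\mu_0)$ and $Q_a=-2+O(\mu_0)$. By (3.3), a locally uniform limit on $\mathbb R$ of layers with a fixed profile is a layer.

On the wall we have $A=b'B$, so $b'$ is Lipschitz. Written out, this relation is
$$S+b'R(b)=b+pb'-\frac1{F(0)}\int_0^1F'(a)\big[Q(a,p)-b-b'(p-P(a,b))\big]\,da. \tag{3.6}$$
Set
$$H=\int_{[0,a]}Q_p(a',p)\,dF(a'),\qquad G=\int_{[0,a]}P_q(a',Q(a,p))\,dF(a').$$
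Differentiating $A=b'B$ along the wall gives, almost everywhere,
$$H+b'^2G=2F(1)b'+2Bb''\qquad(a=1). \tag{3.7}$$
Separating the atom of $dF$, we can write this as
$$F(0)\big[S'+b'^2R'(b)\big]=2F(1)b'+2Bb''+\varrho, \tag{3.8}$$
where $\varrho=O(\varepsilon)$ is *continuous* in $p$, by dominated convergence.

**Lemma 2.** *Let two layers have the same profile, and put $\delta=\sup_{[p-5,p]}|S_1-S_2|$. Then $|a_1-a_2|(p,q)\le C\delta$ where both are defined, and $|Q_1-Q_2|(a,p)\le C\delta$.*

*Proof.* Extend $a_j$ by zero to $q>S_j(p)$. For $q\ge\max_jb_j(p)$, let $m$ be the supremum of $|a_1-a_2|$ on the quadrant $p'\le p$, $q'\ge q$. In (3.3), treat separately the symmetric difference and the intersection of the two triangles. On this quadrant we get
$$|a_1^2-a_2^2|\le C\delta\max_ja_j+C\varepsilon m\min_ja_j^2 .$$
Hence $m\le C\delta+C\varepsilon m$, and $m\le C\delta$. Taking $q=\max_jQ_j(a,p)$ gives $|Q_1-Q_2|\le\delta+4m$. ∎

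### 3.2. The Taylor expansion in time

**Lemma 3.** *Let $Q$ be an analytic layer on $[-10,T)$, with $10\le T<\infty$. If its curve or its wall extends analytically past $T$, then $Q$ extends as an analytic layer past $T$.*

The proof has three parts.

*i. Recurrence relations.* Put $V=Q_p$, $\alpha=A/a$, $c=2/\alpha$ and $D=\partial_a+c\,\partial_p$. Then $Q_a=-cV$, so the characteristics of $D$ are the lines of constant $q$. From (3.4) we get $(A^2)_a=2aFV$, and hence
$$\alpha^2=2\int_0^1\xi\,(FV)(\xi a,p)\,d\xi,\qquad 2a\,\alpha_p=\int_{[0,a]}\big(V(a',p)-V(a,p)\big)\,dF(a'). \tag{3.9}$$
Moreover $V_a+(cV)_p=0$, $DG=F'/V$ and $G(0,p)=F(0)/V(0,p)$.

In this subsection $f_n=\partial_p^nf/n!$ denotes a Taylor coefficient. We differentiate $n$ times, express $c_{n+1}$ through $c\alpha=2$, and express $\alpha_{n+1}$ through the second formula in (3.9). The result is
$$DV_n+\frac\kappa a\big(V_n-V_n(0,p)\big)=(n+1)\sum_{k=1}^nc_k\Big(\frac V\alpha\,\alpha_{n+1-k}-V_{n+1-k}\Big)+E_n, \tag{3.10}$$
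$$DG_n=F'\,(1/V)_n-\sum_{k=1}^n(n+1-k)\,c_kG_{n+1-k}. \tag{3.11}$$
Here $\kappa=F(0)V/\alpha^2\ge1/2$, and
$$E_n=\frac V{a\alpha^2}\int_0^aF'(a')\big(V_n(a',p)-V_n(a,p)\big)\,da'$$
is bounded by $C\mu_0\max_{a'}|V_n(a',p)|$. No coefficient of order above $n$ occurs on the right-hand sides.

We work on $[0,1]\times[0,p_1]$, with $5<p_1<T$. Constants $M$ may depend on the layer and on $T$. They do not depend on $p_1$ or on the parameters $N,K,r_0$ introduced below.

*ii. The first coefficient.* Let $m=\max|V_1|$ and $m_0(p_1)=\max|V_1(0,\cdot)|$. The two formulae (3.9) give $|\alpha_1|\le Cm$ and $|\alpha_1|\le C\mu_0/a$. So for $n=1$ the right-hand side of (3.10) is at most $C\mu_0m/a$.

At a maximum of $|V_1|$ with $a>0$ and $p>0$ we have $V_1DV_1\ge0$, and therefore $m-m_0\le C\mu_0m$. In all cases $m\le2m_0+M$.

If the curve extends past $T$, then $m_0\le M$. If the wall extends, we use the identity
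$$D(G_1/V)=-F'V_1/V^3 .$$
The characteristic through $(1,p)$ starts from $a=0$ within $[p-3,p-1]$. Hence $|G_1(1,p)|\le Cm_0(p-1)+C\mu_0m$ for $p\ge5$.

On the wall, $B=\alpha/b'$, the function $\alpha_1$ is bounded, and $H_1=F(0)V_1(0,p)+O(\mu_0m)$. Differentiating (3.7) thus gives
$$m_0(p_1)\le Cm_0(p_1-1)+C\mu_0m_0(p_1)+M .$$
Finitely many iterations give $m_0\le M$. In either case $V_1$ and $G_1$ are bounded by $M$.

*iii. The generating function.* Let $r(p)=r_0e^{-Kp}$, with $K\ge1$, and put
$$[f]_n=\max r^{n-1}|f_n|,\qquad \zeta[f]=\sum_{n=2}^N[f]_n .$$
We write $\zeta_0$ and $\zeta_1$ when the maxima are taken over $a=0$ and $a=1$ only. Leibniz's rule gives
$$[fg]_n\le\|f\|_\infty[g]_n+\|g\|_\infty[f]_n+r_0\sum_{0<k<n}[f]_k[g]_{n-k}.$$

Suppose that $\zeta[V]+\zeta[G]\le1$ and that $r_0\le1/M$. Expanding reciprocals and the square root in (3.9) in power series, we obtain $\sum_{n=1}^N[f]_n\le M$ for $f=V,\,1/V,\,\alpha,\,c,\,G$. We also obtain $\zeta_0[G]\le C\zeta_0[V]+Mr_0$.

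Multiply (3.10) and (3.11) by $r^{n-1}$, for $n\ge2$. The right-hand sides are then at most $(n-1)\sigma_n$, where $\sum_n\sigma_n\le M$. The weight adds to the left-hand sides a damping coefficient $K(n-1)c\ge K(n-1)$. The region $p\le5$, where analyticity is known, contributes at most $Mr_0$ to each $\zeta$.

We apply the maximum argument of part ii to (3.10), and we integrate (3.11) along characteristics. With $\nu=M(r_0+1/K)$ this gives
$$\zeta[V]\le\zeta_0[V]+\nu,\qquad \zeta[G]\le C\zeta_0[V]+\nu,\qquad \zeta_1[G]\le Ce^{-K}\zeta_0[V]+\nu\le C\nu .$$

If the curve extends past $T$, then $\zeta_0[V]\le Mr_0$. If the wall extends, the second formula in (3.9) gives $\zeta_1[\alpha]\le Mr_0$. Then (3.7) gives $\zeta_1[H]\le C\nu$, whence $\zeta_0[V]\le C\mu_0\zeta[V]+C\nu$. In both cases
$$\zeta[V]+\zeta[G]\le M(r_0+1/K)\le\tfrac12$$
for large $K$ and small $r_0$.

The left-hand side is continuous in $r_0$ and vanishes at $r_0=0$, so it never reaches $1$. The bound therefore holds without our supposition, uniformly in $N$ and $p_1$.

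The Taylor series of $V(a,\cdot)$ at any $p\in[0,T)$ thus converges in a disk of radius $r(T)$, uniformly in $a$. There it stays within $Mr_0$ of $V(a,p)$. This extends $V$ past $T$. It also extends $\alpha$ by (3.9), then $Q_a=-2V/\alpha$, and then $Q$. Equation (3.2), in the form $4aQ_p=Q_a\int_0^aFQ_a\,da'$, persists by the identity theorem. ∎

### 3.3. Doppler damping

To apply Lemma 3 indefinitely to a competitor, we must keep the slope of its curve close to one. Each wall separately only reflects errors back and forth. The competitor must respect *both* walls, however, and at each step we may use the one whose echo is weaker.

For a curve $S$, define $b[S]$ by $|\mathcal T(p,b[S](p))|=2$. This is the wall for $F=1$. Fix a smooth function $g$ of period $100$ that vanishes on $[-30,30]$ and equals $(p-50)^3$ on $[45,55]$. Put
$$S_0=p+\theta g,\qquad \ell_+=S_0^{-1}\circ b[S_0],\qquad \ell_-=b[S_0^{-1}]\circ S_0 .$$
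A characteristic that arrives at the point $p$ of the curve, after one reflection from a wall, left the curve at $\ell_\pm(p)$.

Let $\bar g(p)=\frac12\int_{p-2}^pg$. The implicit function theorem gives, in $C^1$,
$$b[S_0^{\pm1}]=p-2\pm\theta\bar g+O(\theta^2).$$
Consequently
$$\ell_\pm=p-2+\theta\Big(\frac{g(p)-g(p-2)}2\pm g_1(p)\Big)+O(\theta^2),\qquad g_1=\bar g-\frac{g(p)+g(p-2)}2 .$$
On $[47,55]$ we have $g_1'=-2$.

Starting from any $p$, compose fifty of these maps, choosing at step $j$ the sign opposite to that of $g_1'(p-2j)$. The first term in the bracket telescopes. The logarithm of the derivative of the composition at $p$ is therefore
$$-\theta\sum_{j=0}^{49}|g_1'(p-2j)|+O(\theta^2)\le-\theta . \tag{3.12}$$
We fix $\theta>0$ so small that (3.12) holds and $|S_0'-1|\le\mu_0/4$.

**Lemma 4.** *There is $\mu_1>0$ with the following property. Let $I$ be $\mathbb R$, $(-\infty,T)$ or $[0,T)$, let $e\ge0$ be bounded on $I$, and let $j\in\{1,2\}$. Suppose that for both signs and all $p\in I$ (all $p\ge5$ in the third case),*
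$$e(p)\le\big(\ell_\pm'(p)+\mu_1\big)^j\,e(p^\pm)+\rho \tag{3.13}$$
*for some $p^\pm\in I$ within $\mu_1$ of $\ell_\pm(p)$. Then $\sup e\le C\rho$ in the first two cases, and $\sup e\le C(\rho+\sup_{[0,5]}e)$ in the third.*

*Proof.* Iterate (3.13) fifty times with the signs used in (3.12). In the third case, stop on entering $[0,5]$. The points stay within $C\mu_1$ of the exact orbit. For small $\mu_1$, the product of the fifty factors is thus at most $\exp(-\theta/2)$. Taking the supremum gives the claim. ∎

Now consider double layers with $|S'-S_0'|\le2\mu_2$, where $\varepsilon\le\mu_2\ll\mu_1$. Put $p^+=R(b_+(p))$ and $p^-=b_-(S(p))$. On bounded intervals $S$ is within $O(\mu_2)$ of a vertical translate of $S_0$. Hence (3.5) gives
$$p^\pm=\ell_\pm(p)+O(\mu_2),\quad \frac{b_+'(p)}{S_0'(p^+)}=\ell_+'(p)+O(\mu_2),\quad b_-'(S(p))\,S_0'(p)=\ell_-'(p)+O(\mu_2). \tag{3.14}$$
It also gives $b_+-S=b[S_0]-S_0+O(\mu_2)$. Two such curves with the same walls therefore differ by $O(\mu_2)$.

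**Lemma 5.** *Let $\mu_2$ be small. Consider two such double layers, with curves $S$ and $\tilde S$ and the same walls.*

*(a) If both are defined on $\mathbb R$ and have the same profiles, then $S=\tilde S$.*

*(b) Suppose both are analytic, with $S$ defined on $[-10,\infty)$ and $\tilde S$ on $[-10,T)$. Suppose also that $|S'-S_0'|\le3\mu_3$ and that $S-\tilde S=O(\varepsilon)$ in $C^1[0,5]$. Then $|\tilde S'-S_0'|\le C(\mu_3+\varepsilon)$ on $[0,T)$.*

*Proof.* Let $e=|S-\tilde S|$, and form $p^\pm$ with $\tilde S$. At $q=\tilde S(p)$ we have
$$|R(q)-\tilde R(q)|=\frac{e(p)}{S_0'(p)+O(\mu_2)} .$$
Subtract the two versions of (3.6), for the upper layers at $p$ and for the lower layers at $q=\tilde S(p)$. This gives
$$e(p)\le b_+'(p)\,|R-\tilde R|(b_+(p))+\rho,\qquad |R-\tilde R|(q)\le b_-'(q)\,e(p^-)+\rho,$$
with $\rho=C\varepsilon$. By (3.14) these inequalities imply (3.13) with $j=1$.

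In case (a), Lemma 2 allows us to take $\rho=C\varepsilon\sup e$, and Lemma 4 gives $e=0$. In case (b), Lemma 4 gives $|S-\tilde S|\le C\varepsilon$.

Still in case (b), (3.8) shows that $b''$ is bounded and that, for each layer,
$$S'+b'^2R'(b)=2b'+(p-R(b))\,b''+O(\varepsilon).$$
For the two double layers the right-hand sides differ by $O(\varepsilon)$. Moving the argument of $S'$ by $O(\varepsilon)$ changes its value by $O(\mu_3+\varepsilon)$. So, with $e=|S'-\tilde S'|$ and $\rho=C(\mu_3+\varepsilon)$,
$$e(p)\le\frac{b_+'(p)^2}{(S'\tilde S')(p^+)}\,e(p^+)+\rho,\qquad e(p)\le(S'\tilde S')(p)\,b_-'(q)^2\,e(p^-)+\rho .$$
These imply (3.13) with $j=2$, and Lemma 4 concludes the proof. ∎

We fix $\mu_2$. We then fix $\mu_3\le\mu_2/3$ so small that the bound in (b) is at most $\mu_2$ whenever $\varepsilon\le\mu_3$. Finally we take $\varepsilon\ll\mu_3$.

## 4. Proving rigidity

### 4.1. A vessel that performs every experiment

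Let $\mathcal K$ be the set of Lipschitz curves $S:\mathbb R\to\mathbb R$ with $|S'-S_0'|\le\mu_3$. Call $z\in\mathcal Z$ *universal* if it is entire and has the following two properties.

- The path $(p,q)=(z(-it),-z(it))$, $t\ge-25$, is the graph of an analytic function $S_z$ on a half-line, with $|S_z'-S_0'|\le3\mu_3$.
- Every element of $\mathcal K$ is a locally uniform limit of translates $S_z(\cdot+100n_j)-c_j$, with integers $n_j\to\infty$.

We use the Carleman–Nersesyan approximation theorem in the following case (Gaier 1987, Chapter IV, §3). *Let $\mathcal E$ be a closed filled ellipse, symmetric about $\mathbb R$. A function that is continuous on $\mathcal E\cup\mathbb R$ and holomorphic inside $\mathcal E$ can be approximated on $\mathcal E\cup\mathbb R$ by entire functions, within any prescribed positive continuous error.*

**Lemma 6.** *Universal curves are dense in $\mathcal Z$.*

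*Proof.* It suffices to approximate a trigonometric polynomial $z\in\mathcal Z$. The function $Z(t)=z(-it)$ is real for real $t$. For some $\sigma\in(25,26)$ it satisfies $Z'=1+O(\varepsilon)$ on $[-\sigma,\sigma]$.

Redefine $Z$ for real $|t|>\sigma$, keeping it $C^1$ with $\frac12\le Z'\le2$, so that $(Z(t),-Z(-t))$ traces a graph with $|S'-S_0'|\le2\mu_3$. Make this graph reproduce, up to vertical translations, longer and longer pieces of each member of a countable dense family of $C^1$ curves that obey the same bound. The pieces are placed on disjoint intervals centred at multiples of $100$.

Write
$$Z'(t)=G_1(w)+\sinh(\varepsilon t)\,G_2(w),\qquad w=\cosh\varepsilon t .$$
The functions $G_j$ are polynomials on the ellipse $\mathcal E=\{\cosh\varepsilon t:|\mathrm{Re}\,t|\le\sigma\}$ and are continuous on $[1,\infty)$. Extend them continuously to the rest of $\mathbb R$. Approximate them within $\delta e^{-|w|}$ by entire functions, symmetrised so as to be real on $\mathbb R$. Add $O(\delta)e^{-w}$ to the first approximation, so that the new $Z'$ has zero mean over the period $2\pi i/\varepsilon$.

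Integration from $0$ gives an entire, periodic, symmetric curve. Since $\sigma>25$, it tends to $z$ in $\mathcal Z$ as $\delta\to0$. Its path is $O(\delta)$-close in $C^1$ to the prescribed one, and the displacement between the two paths has a limit as $t\to\infty$. A curve of $\mathcal K$ displaced by $O(\delta)$ still obeys the bound $2\mu_3$. So the new curve is universal for small $\delta$. ∎

It remains to show that *universal curves are rigid*. Fix a universal $z$, a function $F\in\mathcal F$ and an admissible pair $\tilde F^\pm$.

The double layer of $F^\pm$ has curve $S_z$. By Lemma 3 it extends analytically to $[-10,\infty)$. In particular its walls $b_\pm$ are analytic there.

The double layer of $\tilde F^\pm$ starts with the same walls. Extend it analytically to a maximal interval $[-10,T)$ on which $|\tilde S'-S_0'|\le2\mu_2$. Its walls remain $b_\pm$, by the identity theorem, and Lemma 5(b) improves the bound to $\mu_2$. If $T$ were finite, Lemma 3 would extend both layers, and their curves would remain inverse to each other. Hence $T=\infty$.

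Say that $\tilde S$ is a *partner* of $S\in\mathcal K$ if $|\tilde S'-S_0'|\le\mu_2$ and there are two double layers on $\mathbb R$ with the same walls, one with curve $S$ and profiles $F^\pm$, the other with curve $\tilde S$ and profiles $\tilde F^\pm$.

Translating our two double layers and applying the Arzelà–Ascoli theorem, we find that every $S\in\mathcal K$ has a partner. By Lemmas 2 and 5(a), the partner and all four layers are unique. By compactness and uniqueness, they depend continuously on $S$ for locally uniform convergence. Note that $\mathcal K$ contains curves that are not even differentiable.

### 4.2. Locating the line of stagnation

Let $S\in\mathcal K$ be piecewise $C^1$ with exactly one corner, at $(p_0,q_0)$. By (3.8), $b_+''$ is continuous for $p<p_0$ and has a non-zero jump at $p_0$. Likewise $b_-''$ is continuous for $q<q_0$ and jumps at $q_0$.

Let $e(p)$ be the essential oscillation of $\tilde S'$ at $p$. The essential oscillation of $\tilde R'$ at $\tilde S(p)$ is then $e(p)/(S_0'(p)^2+O(\mu_2))$.

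Apply (3.8) and (3.14) to the partner. They give (3.13) with $j=2$ and $\rho=0$, for the upper sign when $p<p_0$ and for the lower sign when $p<\tilde R(q_0)$. By Lemma 4, $e=0$ to the left of $\min(p_0,\tilde R(q_0))$.

Suppose that $p_0<\tilde R(q_0)$. The inequality for the lower sign then gives $e(p_0)=0$. For the upper layer of the partner, the left-hand side of (3.8) has zero oscillation at $p_0$, while the right-hand side jumps. This is impossible. Exchanging the two layers excludes $\tilde R(q_0)<p_0$ in the same way. Hence $\tilde S(p_0)=S(p_0)$.

For any given $p_0$, curves with a single corner at $p_0$ are dense in $\mathcal K$. By continuity, *every curve in $\mathcal K$ is its own partner.*

From now on we consider one of the two sides and drop the sign. Return to a curve with one corner, and compare the jumps in (3.8) for the two profiles:
$$F(0)[S']=2B[b''],\qquad \tilde F(0)[S']=2\tilde B[b''] .$$
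Thus $\tilde B=\lambda B$ at $(p_0,b(p_0))$, where $\lambda=\tilde F(0)/F(0)$. By (3.4), $B$ and $\tilde B$ depend continuously on $S$. Since $A=b'B$, we conclude that for every curve in $\mathcal K$,
$$\tilde b=b,\qquad \tilde A=\lambda A\quad\text{on the whole wall.} \tag{4.1}$$

### 4.3. Recovering the vorticity profile

We apply (4.1) to layers whose curve is $p+\nu\varphi(p)$ on $[-20,20]$. Here $\varphi$ is $\cos kp$ or $\sin kp$, with $k$ real, and $\nu\to0$. Such curves are available on either side, because $S_0$ is the identity on $[-30,30]$. We work in $|p|\le10$, with $X=(p-q)/2$ and $\tau=(p+q)/2$.

For $\nu=0$ the layer is invariant under translation in $\tau$, by Lemma 2. Thus $\psi=\Psi(X)=a_0(X)^2/2$ on $0\le X\le d$, with $\Psi''=F(a_0)$. The width $d$ is the same for both profiles. Put $U=F'(a_0)/a_0$, so that $|U|\le C\varepsilon/X$.

Lemma 2 gives $a_\nu-a_0=O(\nu)$. By (3.4), the quotients $(\psi_\nu-\Psi)/\nu$ are uniformly Lipschitz. Along a subsequence they converge to a function $w=O(X)$, and $(F(a_\nu)-F(a_0))/\nu\to Uw$ boundedly for almost every $X$. From (3.3),
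$$4w=F(0)\int_q^p\varphi+\iint_{\mathcal T}Uw .$$
This equation is a contraction for the norm $\sup|w|/X$, so it determines $w$. Combining the cosine and the sine into $\varphi=e^{ikp}$, we obtain
$$w=\tfrac12F(0)\,e^{ik\tau}y(X,k),\qquad y''+k^2y=Uy,\quad y(0)=0,\quad y'(0)=1. \tag{4.2}$$

At fixed $p$ the wall moves to $X=d+\nu\xi+o(\nu)$, where $\xi=-w/\Psi'(d)$. By the first integral in (3.4), the value of $A$ on the wall is
$$\Psi'(d)+\nu\big(w_X+w_\tau+F(1)\xi\big)+o(\nu).$$
The same formulae hold with tildes. Hence (4.1) gives $\tilde\Psi'(d)=\lambda\Psi'(d)$ and $\tilde\xi=\xi$, and then
$$\tilde y(d,k)=y(d,k),\qquad \tilde y'(d,k)=y'(d,k)+c_*\,y(d,k), \tag{4.3}$$
with $c_*$ independent of $k$.

Appendix B shows that (4.3) implies $\tilde y(X,0)=y(X,0)$. Differentiating $\Psi''=F(a_0)$ shows that $\Psi'=F(0)\,y(X,0)$. Therefore $\tilde\Psi=\lambda\Psi$. Both $\Psi$ and $\tilde\Psi$ equal $1/2$ at $X=d$, so $\lambda=1$ and $\tilde F=F$.

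This holds on both sides. Universal curves are thus rigid, and Lemma 6 completes the proof of the Proposition and of the Theorem. ∎

## 5. Concluding remarks

We have shown that smoothness, and even analyticity, does not guarantee that a plane steady flow can be deformed. For the flows of the theorem, no nearby steady flow has a different distribution of vorticity, apart from rescalings. The description of Choffrut & Šverák (2012) can therefore fail completely in the presence of a line of stagnation. Some curves must be excluded from the theorem, since a circular flow can always be deformed.

The Proposition can also be read as the solution of an inverse problem: the two walls determine the relation between vorticity and stream function among all nearby Lipschitz relations. For comparison, the classical uniqueness result of Beretta & Vogelius (1991) for such a relation uses a measured normal derivative, a corner in the boundary and an analytic nonlinearity.

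Our method has two limitations. Mirror symmetry is what makes the equation in imaginary time real, and we have not proved generic isolation without it. We also need a wall on each side of the line of stagnation. The existence of smooth isolated flows in a simply connected domain, or on the flat torus, is not decided here.

## Appendix A. The linear estimate

For a single Fourier mode, (2.4) reads
$$(a^2u')'-k^2a^2u=(a^2f_1)'+ika^2f_2,\qquad u(1)=\beta .$$
Put $N=\|f_1\|_\infty+\|f_2\|_\infty+|k||\beta|$. We show that there is a $C^1$ solution with
$$\|u'\|_\infty+|k|\,\|u\|_\infty\le CN,$$
where $C$ is absolute. Summing over $k$ then gives the bound used in Lemma 1.

For $k=0$, take $u'=f_1$. For $k\ne0$, regard $a$ as the radius in the unit ball of $\mathbb R^3$, with unit radial vector $\mathbf n$. The equation becomes
$$(\nabla^2-k^2)u=\nabla\cdot(f_1\mathbf n)+ikf_2 .$$
The kernel $e^{-|k|a}/(4\pi a)$ has $L^1$ norm $k^{-2}$, and its gradient has $L^1$ norm $2/|k|$. Extend $f_1,f_2$ by zero, convolve, and correct the boundary value by a homogeneous solution. The maximum principle gives $|k|\,\|u\|_\infty\le CN$.

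Next, the function
$$v=u'-f_1=a^{-2}\int_0^aa'^2(k^2u+ikf_2)\,da'$$
satisfies $|v|\le C|k|aN$ and $|v'|\le C|k|N$. This suffices for $|k|\le1$. For $|k|>1$, the mean of $v$ over any interval of length $1/|k|$ is at most $2|k|\,\|u\|_\infty+\|f_1\|_\infty$ in modulus. Together with the bound on $v'$, this gives $|v|\le CN$.

## Appendix B. The Borg–Marchenko argument

We follow Bennewitz (2001), allowing for the singularity of $U$ and for the constant $c_*$. The solution in (4.2) satisfies
$$y(X)=\frac{\sin kX}k+\int_0^X\frac{\sin k(X-X')}k\,U(X')\,y(X')\,dX' .$$
Since $|U|\le C/X$, iteration shows that $y$ is entire in $k$, with
$$|y|\le\frac{CXe^{|\mathrm{Im}\,k|X}}{1+|k|X},\qquad k\,y(d,k)=\sin kd+O\big(e^{|\mathrm{Im}\,k|d}\,|k|^{-1}\log|k|\big)$$
for large $|k|$. In particular (4.3) holds for all complex $k$.

Let $\vartheta$ and $\chi$ solve the same differential equation, with Cauchy data $(1,0)$ and $(0,1)$ at $X=d$. For fixed $X\in(0,d)$ they are entire in $k$, and $\chi=O(e^{|\mathrm{Im}\,k|(d-X)}/|k|)$. Since $y=y(d)\vartheta+y'(d)\chi$, relation (4.3) gives
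$$\frac{\tilde\chi y-\chi\tilde y}{y(d,k)}=\tilde\chi\vartheta-\chi\tilde\vartheta-c_*\chi\tilde\chi .$$
The right-hand side is entire. The left-hand side is $O(1/|k|)$ on the circles $|k|=(n+\frac12)\pi/d$. Both sides therefore vanish.

At $k=0$ the functions $y$ and $\tilde y$ are positive on $(0,d]$, so $\chi/y=\tilde\chi/\tilde y$. Differentiating in $X$ and using the constancy of the Wronskians, we obtain $y(d)/y^2=\tilde y(d)/\tilde y^2$. Hence $y=\tilde y$ at $k=0$.

## References

Alinhac, S. & Métivier, G. 1984 Propagation de l'analyticité des solutions de systèmes hyperboliques non-linéaires. *Invent. Math.* **75**, 189–204.

Arnold, V.I. 1966 Sur la géométrie différentielle des groupes de Lie de dimension infinie et ses applications à l'hydrodynamique des fluides parfaits. *Ann. Inst. Fourier* **16**, 319–361.

Bennewitz, C. 2001 A proof of the local Borg–Marchenko theorem. *Commun. Math. Phys.* **218**, 131–132.

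Beretta, E. & Vogelius, M. 1991 An inverse problem originating from magnetohydrodynamics. *Arch. Ration. Mech. Anal.* **115**, 137–152.

Castro, C. 2013 Exact controllability of the 1-D wave equation from a moving interior point. *ESAIM Control Optim. Calc. Var.* **19**, 301–316.

Cheng, J. & Yamamoto, M. 2002 Identification of convection term in a parabolic equation with a single measurement. *Nonlinear Anal.* **50**, 163–171.

Choffrut, A. & Šverák, V. 2012 Local structure of the set of steady-state solutions to the 2D incompressible Euler equations. *Geom. Funct. Anal.* **22**, 136–201.

Constantin, A. & Escher, J. 2011 Analyticity of periodic traveling free surface water waves with vorticity. *Ann. Math.* **173**, 559–568.

Constantin, P., Drivas, T.D. & Ginsberg, D. 2021 Flexibility and rigidity in steady fluid motion. *Commun. Math. Phys.* **385**, 521–563.

Danielski, A. & Shnirelman, A. 2024 Complex analytic structure of stationary flows of an ideal incompressible fluid. arXiv:2405.06679.

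Drivas, T.D. & Elgindi, T.M. 2023 Singularity formation in the incompressible Euler equation in finite and infinite time. *EMS Surv. Math. Sci.* **10**, 1–100.

Drivas, T.D. & Nualart, M. 2024 A geometric characterization of steady laminar flow. arXiv:2410.18946.

Elgindi, T.M. & Huang, Y. 2026 On the flexibility of 2D Euler steady states. arXiv:2604.12962.

Enciso, A., Fernández, A.J. & Nualart, M. 2026 Isolated yet highly unstable 2D Euler equilibria. arXiv:2611.09444.

Enciso, A., Kepplinger, W. & Peralta-Salas, D. 2024 Isolated steady solutions of the 3D Euler equations. arXiv:2407.12938.

Gaier, D. 1987 *Lectures on Complex Approximation.* Birkhäuser.

Hamel, F. & Nadirashvili, N. 2023 Circular flows for the Euler equations in two-dimensional annular domains, and related free boundary problems. *J. Eur. Math. Soc.* **25**, 323–368.

Isakov, V. 1993 On uniqueness in inverse problems for semilinear parabolic equations. *Arch. Ration. Mech. Anal.* **124**, 1–12.

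Kian, Y., Li, Z., Liu, Y. & Yamamoto, M. 2019 Unique determination of several coefficients in a fractional diffusion(-wave) equation by a single measurement. arXiv:1907.02430.

Lewy, H. 1929 Neuer Beweis des analytischen Charakters der Lösungen elliptischer Differentialgleichungen. *Math. Ann.* **101**, 609–619.

Nadirashvili, N. 2013 On stationary solutions of two-dimensional Euler equation. *Arch. Ration. Mech. Anal.* **209**, 729–745.

Serfati, Ph. 1995 Structures holomorphes à faible régularité spatiale en mécanique des fluides. *J. Math. Pures Appl.* **74**, 95–104.

Shnirelman, A. 2012 On the analyticity of particle trajectories in the ideal incompressible fluid. arXiv:1205.5837.

Stokes, G.G. 1842 On the steady motion of incompressible fluids. *Trans. Camb. Phil. Soc.* **7**, 439–453.

Zheligovsky, V. & Frisch, U. 2014 Time-analyticity of Lagrangian particle trajectories in ideal fluid flow. *J. Fluid Mech.* **749**, 404–430.
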